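\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{fct}{Fact}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\mathsf b}
\newcommand{\wn}{\mathsf n}

\title{Unitary Minimal Models as Scaling Limits of Periodic Anyonic Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every level $k\ge2$, the periodic antiferromagnetic spin-$\frac12$ anyonic chain of $SU(2)_k$ has the diagonal unitary minimal model $M(k+2,k+1)$ as its low energy scaling limit, and that the Koo--Saleur operators converge to the Virasoro generators. Zini and Wang proved this for the Ising chain $k=2$, which is a free fermion model. The chains with $k\ge3$ are interacting. On the way, we determine the complete low energy limit of the twisted XXZ chain with anisotropy $0\le\Delta<1$. The proof uses the Yang--Baxter equation and complex analysis, and no Bethe roots. Open chains and rates of convergence are not treated.
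\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An anyonic chain is a finite quantum system whose Hamiltonian is a sum of Temperley--Lieb (TL) generators $e_j$. Numerics and Bethe ansatz heuristics indicate that the antiferromagnetic spin-$\frac12$ chain of $SU(2)_k$ is described at low energy by the unitary minimal model $M(k+2,k+1)$ \cite{Fei}. Koo and Saleur \cite{KS} proposed that the whole Virasoro algebra is already visible on the lattice, in the Fourier modes of $e_j$ and $[e_j,e_{j+1}]$. Zini and Wang \cite{ZW} gave these statements a precise meaning, proved them for $k=2$, and conjectured that they hold at all levels. Their proof diagonalizes the Ising chain by free fermions. That method is unavailable for $k\ge3$, starting with the golden chain.

We prove the statement for periodic chains at every level. There are two difficulties. One has to show that the chain has no low energy states besides the expected ones. One also has to show that the energy density splits into a left-moving and a right-moving part.

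Both are resolved by the same observation. At a very large spectral parameter, the transfer matrix sees only one of the two chiralities. At a very small one it sees only the other. The $R$-matrix that exchanges these two transfer matrices is almost diagonal, and this gives a discrete wave equation for the energy density. It also gives a differential equation for the dependence of each energy level on the loop weight. We use that equation to carry the spectrum from the free fermion point to the interacting chains.

\section{Preliminaries and outline of main results}

\subsection{Unitary minimal models and the free boson}

Put $p=k+2$. The unitary minimal model at level $k$ has
\[
c=1-\frac{6}{p(p-1)},\qquad h_{r,s}=\frac{((p-1)r-ps)^2-1}{4p(p-1)},\qquad 1\le r\le p-1,\quad 1\le s\le p-2 .
\]
Let $\mathcal V_{c,h}$ be the irreducible Virasoro module of lowest weight $h$. The diagonal theory is
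$\mathcal V=\bigoplus_h\mathcal V_{c,h}\otimes\mathcal V_{c,h}$,
where $h$ runs over the distinct $h_{r,s}$. The operators $L_m$ and $\bar L_m$ act on the two factors. All modules consist of finite energy vectors, and are completed when necessary.

For $g>0$, let $\mathcal F_\lambda$ be the unitary Fock module of $[a_m,a_n]=\frac{m}{2g}\delta_{m+n,0}$ with $a_0=\lambda$. It carries the Sugawara operators
$T_m=g\sum_n{:}a_na_{m-n}{:}-\frac1{24}\delta_{m,0}$.
For real $\phi$ we put
\begin{equation}\label{eq:boson}
\mathcal F^\phi=\bigoplus_{S\in\Z}\ \bigoplus_{u\in\Z+\phi/\pi}\mathcal F_{(S+u/g)/2}\otimes\mathcal F_{(S-u/g)/2}.
\end{equation}
Operators on the second factor are barred. The lowest eigenvalue of $T_0+\bar T_0$ on a summand is $\frac g2S^2+\frac{u^2}{2g}-\frac1{12}$.

\subsection{Anyonic chains and XXZ chains}

The number $N$ of sites is even, and sites are counted modulo $N$. For $0<\gamma\le\frac\pi2$ set
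\[
\eta=\frac\gamma\pi,\qquad g=1-\eta,\qquad v=\frac{\sin\gamma}{\eta},\qquad
e_\infty=\sin\gamma\int_{\mathbb R}\frac{\sinh(\pi-\gamma)s}{\sinh\pi s\,\cosh\gamma s}\,ds .
\]
To an energy density $h_j$ we attach the modes
\[
H_m=\frac{N}{2\pi v}\sum_je^{2\pi im(j+\frac12)/N}h_j,\qquad
P_m=\frac{N}{2\pi iv^2}\sum_je^{2\pi im(j+1)/N}[h_j,h_{j+1}].
\]
The Hamiltonian is $H_0$. In our chains $[h_i,h_j]=0$ for $|i-j|>1$, and therefore
\begin{equation}\label{eq:HH}
[H_m,H_n]=\tfrac N\pi\sin\tfrac{\pi(m-n)}N\;P_{m+n}.
\end{equation}

\emph{The anyonic chain.} Take $\gamma=\pi/p$ and label the anyons by $l=2\cdot\mathrm{spin}+1$. The space $\mathcal W_N$ has an orthonormal basis of closed paths $(l_1,\dots,l_N)$ in $\{1,\dots,p-1\}$, with $|l_{j+1}-l_j|=1$ and $l_1$ odd. The generator $e_j$ changes only $l_j$, and its matrix element is
\[
\delta_{l_{j-1},l_{j+1}}\frac{\sqrt{\sin(\gamma l_j)\sin(\gamma l_j')}}{\sin(\gamma l_{j-1})}.
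\]
We write $\widetilde H_m,\widetilde P_m$ for the modes of $h_j=e_\infty-e_j$.

\emph{The XXZ chain.} On $(\mathbb C^2)^{\otimes N}$, with twist $\phi$, take
\[
h_j=e_\infty-e^{-2i\phi/N}\sigma_j^+\sigma_{j+1}^--e^{2i\phi/N}\sigma_j^-\sigma_{j+1}^+-\tfrac12\cos\gamma\,(1-\sigma_j^z\sigma_{j+1}^z).
\]
The anisotropy is $\Delta=\cos\gamma$. The symbols $H_m,P_m$ will refer to this chain. We also put
\[
J_m=\tfrac12\sum_je^{2\pi imj/N}\sigma_j^z,\qquad S=J_0,\qquad I_m=\pi\,\partial_\phi H_m .
\]
Conjugation by $\exp(\pi i\sum_jj\sigma_j^z/N)$ shifts $\phi$ by $\pi$ and fixes every $J_m$.

\emph{Scaling limits.} Following \cite{ZW}, we say that $(\mathcal W_N,H_0)$ has \emph{strong scaling limit} $(\mathcal V,H)$ if there are isometries $\rho_N:\mathcal W_N\to\mathcal V$ with nested ranges and with two properties. First, for each $\mathcal E\notin\operatorname{spec}H$ and large $N$, $\rho_N$ maps the spectral subspace of $H_0$ below $\mathcal E$ onto that of $H$. Second, $\rho_NH_0\rho_N^\dagger w\to Hw$ for all $w\in\mathcal V$.

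We write $O_N\xrightarrow{SL}O$ if the matrix elements of $\rho_NO_N\rho_N^\dagger$ on $\mathcal V$ converge to those of $O$. The convergence is \emph{strong} if $\rho_NO_N\rho_N^\dagger w\to Ow$ in norm for all $w\in\mathcal V$.

\subsection{Outline of main results}

\begin{thm}\label{thm:main}
Let $k\ge2$. As $N\to\infty$ through even integers, the following hold.
\begin{enumerate}
\item $(\mathcal W_N,\widetilde H_0)$ has strong scaling limit $(\mathcal V,\ L_0+\bar L_0-\frac c{12})$.
\item For every $m\ne0$, $\ \widetilde H_m\xrightarrow{SL}L_m+\bar L_{-m}$ strongly.
\item For every $m$, $\ \widetilde P_m\xrightarrow{SL}L_m-\bar L_{-m}$.
\end{enumerate}
Thus the Koo--Saleur operators $\frac12(\widetilde H_m\pm\widetilde P_m)+\frac c{24}\delta_{m,0}$ have scaling limits $L_m$ and $\bar L_{-m}$.
\end{thm}

Taking the sum of the modes $m$ and $-m$ in (2), and their difference in (3), gives the periodic cosine and sine formulas of \cite[Theorem 3.1]{ZW}, now for all $k$. No condition on the parity of $N/2$ is needed.

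\begin{cor}\label{cor:unitary}
Let $\sum f_me^{im\theta}$ be a real trigonometric polynomial. Then $\exp(i\sum f_m\widetilde H_m)$ converges strongly to $\exp\big(i\sum f_m(L_m+\bar L_{-m})-\frac{ic}{12}f_0\big)$. Finite products of such unitaries converge strongly to the corresponding products.
\end{cor}

Theorem \ref{thm:main} is deduced in section \ref{sec:anyon} from the following result.

\begin{thm}\label{thm:xxz}
For $0<\gamma\le\frac\pi2$ and every $\phi$, the XXZ chain has strong scaling limit $(\mathcal F^\phi,T_0+\bar T_0)$. For every $m$, $\ J_m\xrightarrow{SL}a_m+\bar a_{-m}$ and $H_m\xrightarrow{SL}T_m+\bar T_{-m}$ strongly.
\end{thm}

Section \ref{sec:transfer} estimates all eigenvalues of the transfer matrix. Section \ref{sec:wave} proves the wave equation, and section \ref{sec:flow} the differential equation in $\gamma$. Section \ref{sec:xxz} combines them to prove Theorem \ref{thm:xxz}.

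\subsection{Previous works}

Convergence of Koo--Saleur operators is known for models built from free fermions. The Ising chain is treated in \cite{ZW}, and general lattice fermions, with error estimates, in \cite{OS}. For interacting chains there is detailed numerical evidence \cite{KS,GJS}, and a rigorous derivation is described as open in \cite{EW}.

The spectrum in Theorem \ref{thm:xxz} was predicted in \cite{Hal,ABB}. Kozlowski \cite{Koz} proved conformal asymptotics for particle--hole Bethe states with real roots in a magnetic field. It is not shown there that these states exhaust the low energy spectrum.

For two-dimensional models, convergence of the six-vertex height function to the Gaussian free field is proved in \cite{DKLM,ADHLM,O1}, and conformal limits of random-cluster interfaces in \cite{O2}. We do not use these results. The closest in method is \cite{O1}, which works in infinite volume and starts from Bethe roots. It uses transfer matrices with a marked auxiliary line, their spectral values as inner functions, and the decoupling of distant spectral parameters. Sections \ref{sec:transfer} and \ref{sec:wave} are finite volume relatives of these ideas.

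Several other ingredients come from physics. The inversion relation is classical \cite{Bax}, and it was used for conformal spectra, under assumptions on zeros, in \cite{KP}. Transfer matrices with a derivative of $R$ inserted between two auxiliary lines appear in \cite{Poz}. Their functional equation is a form of the one in \cite{AK}. The factorization in section \ref{sec:flow} is modelled on Zamolodchikov's \cite{Zam}. The passage from XXZ chains to anyonic chains is due to \cite{Pas,DSZ}.

\section{Transfer matrices at low energy}\label{sec:transfer}

\emph{Notation.} Fix $\gamma_0>0$ and let $\gamma\in[\gamma_0,\frac\pi2]$. We work in one eigenspace of $S$ at a time. The letters $C$ and $\kappa$ denote large and small positive constants, independent of $N,\gamma,\phi,S$. If a statement involves an energy bound $E_*$, a mode $m$ or a tolerance $\delta$, they may depend on these. Put
\[
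\nu(z)=\min(|z|,|z|^{-1}),\qquad \epsilon_N(z)=\Big|\frac{z-1}{z+1}\Big|^N,\qquad Y=\frac{N}{\log^2N},
\]
and let $\mathcal D$ be the half-annulus $\{1/Y\le|z|\le Y,\ \im z\ge0\}$.

\subsection{The inversion relation}

Let $\wa(x)=\sin(\gamma+i\eta x)$ and $\wb(x)=\sin(-i\eta x)$. The six-vertex $R$-matrix is
\[
R(x)=\frac1{\wn(x)}\begin{pmatrix}\wa&&&\\&\wb&\sin\gamma&\\&\sin\gamma&\wb&\\&&&\wa\end{pmatrix},\qquad
\log\frac{\wa(x)}{\wn(x)}=i\int_0^\infty\frac{\sin(2\eta xs)\sinh(\pi-\gamma)s}{s\,\sinh\pi s\,\cosh\gamma s}\,ds .
\]
The normalization satisfies $\wn(i\pi-x)=\wn(x)$ and $\wn(x)\wn(-x)=\wa(x)\wa(-x)$. These relations continue $\wn$ without zeros to $-\pi<\im x<2\pi$. Also $\log|\wn|=\eta|\re x|+O(1)$ on $0\le\im x\le\pi$.

\begin{fct}[see \cite{Bax}]\label{fct:R}
$R$ satisfies the Yang--Baxter equation, and $R(0)$ is the swap. We have $R(x)^{-1}=R(-x)=R(\bar x)^\dagger$. The crossing relation is $R(i\pi-x)=\sigma_1^xR(x)^{t_1}\sigma_1^x$. The eigenvectors of $R$ do not depend on $x$ or $\gamma$.
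\end{fct}

Let $\mathcal X=\{|\im x|\le\frac\pi2\}\cup\{|\im x|\le\pi,\ |\re x|\ge\frac12\}$. On $\mathcal X$, the matrices $R^{\pm1}$ and their first derivatives in $x$ and $\gamma$ are bounded. Shifting the contour in the integral, and using the relations for $\wn$, gives
\begin{equation}\label{eq:Rinf}
R(x)=\exp\big(\tfrac i2(\pi-\gamma)\,\sigma^z\otimes\sigma^z\big)+O(e^{-\kappa\re x})\qquad(x\in\mathcal X,\ \re x\to+\infty).
\end{equation}
The same estimate holds for the first derivatives.

For an auxiliary space $\alpha=\mathbb C^2$ and $z=e^x$, define
\[
L_{\alpha j}(z)=e^{i\phi\sigma_\alpha^z/N}R_{\alpha j}(x),\qquad U_\alpha(z)=L_{\alpha N}(z)\cdots L_{\alpha1}(z),\qquad t(z)=\tr_\alpha U_\alpha(z).
\]
The strip $0\le\im x\le\pi$ is the upper half-plane in $z$, and $-z$ corresponds to $x+i\pi$. The matrices $t(z)$ commute. Let $\tau$ be the unit shift. The usual expansion at $x=0$ gives
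\begin{equation}\label{eq:charges}
t(1)=e^{2i\phi S/N}\tau,\qquad \partial_x\log t\,|_{x=0}=\tfrac{2\pi i}NH_0,\qquad \partial_x^2\log t\,|_{x=0}=\tfrac{2\pi i}NP_0 .
\end{equation}
Let $\Pi_0$ be the projection onto ${\uparrow\downarrow}+{\downarrow\uparrow}$ in two auxiliary spaces $\alpha',\alpha$. The next lemma is proved in the appendix.

\begin{lem}\label{lem:inv}
\begin{enumerate}
\item For $\im z\ge0$ we have $t(z)^\dagger=t(-\bar z)$. Each auxiliary matrix entry of a product of consecutive $L_{\alpha j}(z)$ has norm at most $1$.
\item $\Pi_0R_{\alpha'j}(x+i\pi)R_{\alpha j}(x)=\Pi_0$.
\item For $\re z\ge0$, the auxiliary entries of $U_{\alpha'}(-z)U_\alpha(z)(1-\Pi_0)$ have norm at most $C(\cos\gamma)^{-1/2}\epsilon_N(z)$. Moreover
\[
t(z)t(-z)=1+\mathsf r(z),\qquad \|\mathsf r(z)\|+\|\partial_\phi\mathsf r(z)\|\le C\epsilon_N(z).
\]
\end{enumerate}
\end{lem}

In particular, the $t(z)$ have an orthonormal basis of joint eigenvectors. From now on, ``eigenvector'' means a member of such a basis.

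\subsection{Eigenvalues}

\begin{lem}\label{lem:eigen}
Let $\Lambda(z)$ be a joint eigenvalue, $E$ its energy, and $M=|E|+1$.
\begin{enumerate}
\item $E\ge-C$ and $\log|\Lambda(i)|\le(C-\kappa E)/N$.
\item If $M\le\kappa N$, then $\Lambda(1)=\sigma e^{2\pi iP/N}$ with $\sigma=\pm1$ and $|P|\le CM$. The eigenvalue of $P_0$ is $P+O(M^2/N)$. The numbers $A=\frac12(E+P)$ and $\bar A=\frac12(E-P)$ are at least $-C-CM^2/N$. For $y>0$ with $y+y^{-1}\le\kappa N/M$,
\begin{equation}\label{eq:Lambda}
\log\sigma\Lambda(iy)=-\frac{2\pi}N\big(Ay+\bar Ay^{-1}\big)+O\Big(\frac{M^2}{N^2}(y+y^{-1})^2\Big).
\end{equation}
\item If $E\le E_*$, then $\Lambda$ has no zero in $\mathcal D$, and $|\log\sigma\Lambda|\le C/\log N$ there.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\wn^N\Lambda$ is a nonzero Laurent polynomial in $e^{\eta x}$. So $\Lambda$ has finitely many zeros $\theta$ in the upper half-plane. Also $-\log|\Lambda|$ is their Green potential plus the Poisson integral of the boundary values
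$w(\xi)=-\frac12\log(1+\mathsf r(|\xi|))$, where $\mathsf r$ now denotes the eigenvalue. Hence
\begin{equation}\label{eq:mu}
\frac{\Lambda'(z)}{i\Lambda(z)}=\int\frac{d\mu(\theta)}{(z-\theta)(z-\bar\theta)},\qquad
\mu=\sum_\theta2\im\theta\;\delta_\theta+\frac1\pi w(\xi)\,d\xi .
\end{equation}
At $z=1$ this reads $\int|1-\theta|^{-2}d\mu=2\pi E/N$. We have $w\ge-C\epsilon_N(|\xi|)$ and $\int_0^\infty\epsilon_N(\xi)(1-\xi)^{-2}d\xi=1/(N-1)$. Therefore $E\ge-C$, and
\begin{equation}\label{eq:mass}
\int|1-\theta|^{-2}\,d|\mu|\le CM/N .
\end{equation}

For $|\arg z|\le\frac\pi4$ we have $\epsilon_N(z)\le e^{-\kappa N\nu(z)}$. Use the inversion relation and the symmetry $\theta\mapsto-\bar\theta$. They show that a zero within angle $\frac\pi4$ of the real axis has $\nu(\theta)\le C/N$. They also show that $|w|\le C\epsilon_N(|\xi|)$ where $\nu(\xi)\ge C/N$. Thus the disc $|1-\theta|<\frac12$ contributes at most $C/N$ to \eqref{eq:mass}. Outside that disc, the Green and Poisson kernels at $z=i$ dominate a multiple of the weight in \eqref{eq:mass}. This proves (1).

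Every other zero contributes at least $\kappa\nu(\theta)$ to \eqref{eq:mass}. So all zeros satisfy $\nu(\theta)\le CM/N$. For $M\le\kappa N$ it follows that
\[
\int\frac{\nu(\theta)}{(1-|\theta|)^2}\,d|\mu|\le\frac{CM^2}{N^2}.
\]
An extra factor $|1-|\theta||^{-1}$ near the unit circle is harmless, because $w$ vanishes to order $N$ at $\pm1$.

In \eqref{eq:mu}, replace the kernel by $|\theta|^{-2}$ if $|\theta|>1$, and by $z^{-2}$ if $|\theta|<1$. Suppose $|z|=1$, or $z=iy$ in the stated range. Then the error in the kernel is at most $C(|z|+|z|^{-3})\nu(\theta)(1-|\theta|)^{-2}$. We obtain
\[
\frac{\Lambda'(z)}{i\Lambda(z)}=\frac{2\pi}N\big(A'+\bar A'z^{-2}\big)+O\Big(\frac{M^2}{N^2}(|z|+|z|^{-3})\Big),\qquad -C\le A',\bar A'\le CM .
\]
This formula may be differentiated once at $z=1$.

Integrate it from $z=i$. Since $\Lambda(i)$ is real and $|\Lambda(1)|=1$, the constant of integration is $\log(\pm1)+O(M^2/N^2)$. Now \eqref{eq:charges} shows that $E$, $P$ and the eigenvalue of $P_0$ equal $A'+\bar A'$, $A'-\bar A'$ and $A'-\bar A'$, up to $O(M^2/N)$. This proves (2).

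For (3), the potential representation and \eqref{eq:mass} give $\log|\Lambda|=O(Y/N)$ on the half-annulus with $2Y$ in place of $Y$. The inversion relation extends this bound to $-\frac\pi4\le\arg z\le\frac{5\pi}4$. The gradient estimate for harmonic functions then gives $z\Lambda'/\Lambda=O(Y/N)$ on $\mathcal D$. Integrate from $z=i$.
\end{proof}

For eigenvectors $\psi,\chi$ we write $D_\chi(z)=\Lambda_\chi(z)-\Lambda_\psi(z)$.

\begin{cor}\label{cor:sep}
Let $E_\psi\le E_*$ and $0<\delta\le1$, and let $N$ be large.
\begin{enumerate}
\item Unless $D_\chi(1)=0$ and $|E_\chi-E_\psi|\le\delta$, there is $y\in2^\Z\cap[1/N,N]$ with $|D_\chi(iy)|\ge\kappa$.
\item Suppose $\Lambda_\chi(1)=e^{-2\pi im/N}\Lambda_\psi(1)$ and $2^n\le E_\chi\le2^{n+1}$, where $C\le2^n\le N^{9/10}$. Then $|D_\chi(iy)|\ge\kappa$ and $|D_\chi(i/y)|\ge\kappa$ at $y=\kappa_1N2^{-n}$, for a small constant $\kappa_1$.
\end{enumerate}
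\end{cor}

\begin{proof}
Suppose $E_\chi$ lies between a large constant and a small multiple of $N$. Use \eqref{eq:Lambda} with $y^{\pm1}$ comparable to $\kappa_1N/E_\chi$. The error is $O(\kappa_1^2)$. One of $A_\chi,\bar A_\chi$ is at least $E_\chi/2$. At the corresponding point, $\log|\Lambda_\chi|$ is below a negative multiple of $\kappa_1$, while $\log|\Lambda_\psi|$ is much smaller in size. In (2) we have $P_\chi=P_\psi-m$. So both $A_\chi$ and $\bar A_\chi$ are $E_\chi/2+O(1)$, and both points work.

For larger $E_\chi$, take $y=1$ and use Lemma \ref{lem:eigen}(1).

Finally, let $E_\chi$ be bounded. If the signs $\sigma$ differ, take $y=1$. Otherwise $P_\chi-P_\psi$ is an integer, so $A$ or $\bar A$ differs by at least $\delta/2$. Then take $y^{\pm1}$ to be a sufficiently small multiple of $N$.
\end{proof}

\section{The discrete wave equation}\label{sec:wave}

For a matrix $X$ on the auxiliary space, let $t_j[X](z)$ be $t(z)$ with $X$ inserted between $L_{\alpha,j+1}$ and $L_{\alpha j}$. Define $t_j[X](z,z')$ in the same way for two auxiliary spaces, using the factors $L_{\alpha j}(z)L_{\beta j}(z')$. By Lemma \ref{lem:inv}(1), these operators have norm at most $C\|X\|$. Put
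\[
\Sigma_j=t_j[\sigma^z],\qquad \Sigma=\frac1N\sum_j\Sigma_j=-i\,\partial_\phi t .
\]

\begin{lem}\label{lem:wave}
Let $z=e^x$ and $z'=e^{x'}$ lie in the closed upper half-plane, with $x-x'\in\mathcal X$. Then each of
\[
[\Sigma_j(z),t(z')],\qquad [[J_m,t(z)],t(z')],\qquad [[H_m,t(z)],t(z')]
\]
has norm at most $C\nu(z/z')^\kappa$.
\end{lem}

\begin{proof}
Write $R=R_{\alpha\beta}(x-x')$. The Yang--Baxter equation reads $RL_{\alpha j}L_{\beta j}=L_{\beta j}L_{\alpha j}R$. It gives
\[
[\Sigma_j(z),t(z')]=t_j[\sigma_\alpha^z-R^{-1}\sigma_\alpha^zR](z,z'),
\]
and the inserted matrix is small by \eqref{eq:Rinf}. Spin conservation gives $[\sigma_j^z,t]=\Sigma_{j-1}-\Sigma_j$. Summation by parts proves the bound for $J_m$.

Let $\dot t_j$ be $t$ with $L_{\alpha j}$ replaced by $\partial_xL_{\alpha j}$. Differentiate the Yang--Baxter equation for $\alpha,j,j+1$ where the last two spectral parameters coincide. This gives Sutherland's relation $\frac iv[h_j,t]=\dot t_j-\dot t_{j+1}$.

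Differentiating the equation for $\alpha,\beta,j$ in $x$ gives
\[
(\partial_xL_{\alpha j})L_{\beta j}-R^{-1}L_{\beta j}(\partial_xL_{\alpha j})R=[L_{\alpha j}L_{\beta j},\,R^{-1}\partial_xR].
\]
Hence $[\dot t_j(z),t(z')]=\Omega_{j-1}-\Omega_j$, where $\Omega_j=t_j[R^{-1}\partial_xR](z,z')$. Together,
\[
\tfrac iv\,[[h_j,t(z)],t(z')]=\Omega_{j-1}-2\Omega_j+\Omega_{j+1}.
\]
Two summations by parts gain a factor $N^{-2}$. This cancels the prefactor of $H_m$ and the number of terms. Finally $\|\Omega_j\|\le C\nu(z/z')^\kappa$ by \eqref{eq:Rinf}.
\end{proof}

\begin{lem}\label{lem:chiral}
Let $E_\psi\le E_*$ and $\delta>0$.
\begin{enumerate}
\item Let $X=J_m$ or $H_m$ with $m\ne0$. Then $\|X\psi\|\le C$. Up to an error of norm $O(N^{-\kappa})$, $X\psi$ is a combination of eigenvectors $\chi$ with bounded energy, with $P_\chi=P_\psi-m$, and with $|A_\chi-A_\psi|\le\delta$ or $|\bar A_\chi-\bar A_\psi|\le\delta$.
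\item $\displaystyle\sum_{|E_\chi-E_\psi|\ge\delta}\frac{|(\chi,I_0\psi)|^2}{(E_\chi-E_\psi)^2}=O(N^{-\kappa})$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $x_\chi=(\chi,X\psi)$ in case (1). In case (2), put $x_\chi=(\chi,I_0\psi)/(E_\chi-E_\psi)$ and $m=0$; then differentiating $[t,H_0]=0$ gives $\pi(\chi,\partial_\phi t\,\psi)=D_\chi x_\chi$. In both cases, translation covariance forces $\Lambda_\chi(1)=e^{-2\pi im/N}\Lambda_\psi(1)$. Lemma \ref{lem:wave} gives
\begin{equation}\label{eq:weights}
\sum_\chi|x_\chi|^2\,|D_\chi(iy)|^2\,|D_\chi(iy')|^2\le C\nu(y/y')^\kappa .
\end{equation}

\emph{Bounded energies.} Take $y=1/y'$ to be a small multiple of $N$. By \eqref{eq:Lambda}, the $\chi$ for which both $A$ and $\bar A$ change by at least $\delta/2$ have total weight $O(N^{-\kappa})$. If $m\neq0$, one of the two changes by at least $\frac12$. Taking $y=y'$ at either end then bounds the total weight by $C$.

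\emph{Energies from a large constant up to $N^{9/10}$.} By Corollary \ref{cor:sep}(2) and \eqref{eq:weights}, the block $2^n\le E_\chi\le2^{n+1}$ has weight at most $C(2^n/N)^\kappa$. The sum over $n$ is $O(N^{-\kappa})$.

\emph{Energies above $N^{9/10}$.} Let $O$ be a sum of $N$ translates of local operators of bounded norm, with bounded coefficients. Then
\[
\sum_\chi(E_\chi-E_\psi)\big(|(\chi,O\psi)|^2+|(\psi,O\chi)|^2\big)=(\psi,[O^\dagger,[H_0,O]]\psi)\le CN^2 .
\]
The negative terms on the left total at most $CN^2$ in size. So the part of $O\psi$ above energy $N^{9/10}$ has squared norm at most $CN^{11/10}$.

The operators $I_0$, $[H_0,J_m]$ and $N^{-1}[H_0,[H_0,H_m]]$ all have the form of $O$. For the last one, use \eqref{eq:HH} and sum by parts. This is possible because $[\sum_ih_i,[h_j,h_{j+1}]]$ is the difference of a local operator and its translate, which is the local form of $[H_0,P_0]=0$. Dividing by the energy differences, the remaining weight is $O(N^{-7/10})$ in the first two cases and $O(N^{-1/2})$ in the third.
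\end{proof}

\section{Dependence on the anisotropy}\label{sec:flow}

\subsection{A reflection lemma}

Call an analytic function $F$ on $\mathcal D$, with values in a Hilbert space, \emph{almost odd} if
\[
\|F\|\le C\quad\text{on }\mathcal D,\qquad \|F(\xi)+F(-\xi)\|\le N^C\epsilon_N(\xi)\quad\text{for }1/Y\le\xi\le Y .
\]
Let $\Gamma$ be the union of the two boundary arcs of $\mathcal D$. Integrating counterclockwise over the upper half-circles, put
\[
\ell_+F=\frac1{\pi i}\int_{|\zeta|=Y}F(\zeta)\frac{d\zeta}{\zeta^2},\qquad
\ell_-F=\frac1{\pi i}\int_{|\zeta|=1/Y}F(\zeta)\,d\zeta .
\]
Both are $O(1/Y)$.

\begin{lem}\label{lem:odd}
If $F$ is almost odd, then for $z\in\mathcal D$ with $|z|=1$, and for $z\in\{i/2,2i\}$,
\[
F(z)=\frac1{2\pi i}\int_\Gamma\frac{2zF(\zeta)}{\zeta^2-z^2}\,d\zeta+O(N^{-10})=z\,\ell_+F+z^{-1}\ell_-F+O(Y^{-3}).
\]
The formula may be differentiated once at $z=1$. It also holds with $Y/2$ in place of $Y$.
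\end{lem}

\begin{proof}
Apply Cauchy's formula on $\mathcal D$ with the kernel $2z/(\zeta^2-z^2)$. The kernel is even in $\zeta$, so the two real segments combine into an integral of $F(\xi)+F(-\xi)$. That integral is negligible, since $\epsilon_N\le e^{-\kappa\log^2N}$ there and $\epsilon_N$ vanishes to order $N$ at $1$. Now expand the kernel on the two arcs.
\end{proof}

\subsection{The flow equation}

The commuting self-adjoint matrices $t(iy)$ are analytic in $\gamma$. Apply Rellich's theorem \cite[II.6]{Kato} to a generic real combination of finitely many of them. This gives a basis of eigenvectors $\psi$ that is analytic in $\gamma$. Put $\widehat E=-\frac N{2\pi}\log|\Lambda_\psi(i)|$. At bounded energy, $\widehat E=E_\psi+O(1/N)$ by \eqref{eq:Lambda}.

\begin{thm}\label{thm:flow}
Let $\gamma\le\frac\pi2-N^{-3}$, $E_\psi\le E_*$ and $0<\delta\le1$. Let $\Pi$ project onto the eigenvectors $\chi$ with $D_\chi(1)=0$ and $|E_\chi-E_\psi|\le\delta$. Then, uniformly,
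\[
\partial_\gamma\widehat E=\frac1{2\pi}\big(\|\Pi I_0\psi\|^2-S^2\big)+o(1).
\]
\end{thm}

\begin{proof}
Put $X=R^{-1}\partial_\gamma R$. For $z,z'\in\mathcal D$ with $x-x'\in\mathcal X$, define
\[
\Omega(z,z')=\tr_{\alpha\beta}\big(U_\alpha(z)U_\beta(z')X_{\alpha\beta}(x-x')\big),\qquad
\omega(z,z')=\frac{(\psi,\Omega(z,z')\psi)}{\Lambda_\psi(z)\Lambda_\psi(z')} .
\]
The function $\omega$ is bounded, by Lemmas \ref{lem:inv}(1) and \ref{lem:eigen}(3).

\emph{Step 1: three identities.} At $z'=1$ the line $\beta$ consists of swaps, which move $X$ onto site $1$. So $\Omega(z,1)t(1)^{-1}$ is $t(z)$ with $L_{\alpha1}$ replaced by $\partial_\gamma L_{\alpha1}$. By translation invariance,
\begin{equation}\label{eq:HF}
\partial_\gamma\log\Lambda_\psi(i)=N\omega(i,1).
\end{equation}

Next, $X$ commutes with $R$, and $X(-x)=-X(x)$. Exchanging the two lines by the Yang--Baxter equation gives
\begin{equation}\label{eq:anti}
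\omega(z',z)=-\omega(z,z').
\end{equation}

For the third identity let $z>0$, and put $W=R_{\alpha'\beta}(x+i\pi-x')R_{\alpha\beta}(x-x')$. Lemma \ref{lem:inv}(2) gives $\Pi_0W=\Pi_0$ for every $\gamma$. Hence $\Pi_0W^{-1}\partial_\gamma W=0$. Also
\[
W^{-1}\partial_\gamma W=X_{\alpha\beta}+R_{\alpha\beta}^{-1}X_{\alpha'\beta}R_{\alpha\beta}.
\]
Take the trace of this against the three lines. In the second term, the conjugation by $R_{\alpha\beta}$ exchanges the lines $\alpha$ and $\beta$. The result is
\[
\tr\big(U_{\alpha'}(-z)U_\alpha(z)U_\beta(z')\,W^{-1}\partial_\gamma W\big)=t(-z)\Omega(z,z')+\Omega(-z,z')t(z).
\]
On the left we may insert $1-\Pi_0$ after $U_\alpha(z)$. By Lemma \ref{lem:inv}(3) and $\cos\gamma\ge\kappa N^{-3}$,
\begin{equation}\label{eq:odd}
|\omega(z,z')+\omega(-z,z')|\le N^C\epsilon_N(z).
\end{equation}
This holds whenever $x-x'$ and $x+i\pi-x'$ lie in $\mathcal X$.

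\emph{Step 2: expansion in both variables.} For imaginary $z'$, \eqref{eq:odd} shows that $\omega(\cdot,z')$ is almost odd. For $z\in\Gamma$, \eqref{eq:anti} and \eqref{eq:odd} show that $\omega(z,\cdot)$ is almost odd on the half-annulus of radius $Y/2$. Apply Lemma \ref{lem:odd} first in $z$, and then in $z'$ under the integral. For $z\in\{1,\frac i2,i,2i\}$ and $z'\in\{\frac i2,i,2i\}$ we get
\[
\omega(z,z')=c_{++}zz'+c_{+-}\frac z{z'}+c_{-+}\frac{z'}z+\frac{c_{--}}{zz'}+O(Y^{-4}).
\]
Here $c_{+-}$ is obtained by applying $\ell_+$ on $|z|=Y$ and $\ell_-$ on $|z'|=2/Y$.

By \eqref{eq:anti}, $\omega$ vanishes at the three diagonal points. So $c_{++}$, $c_{--}$ and $c_{+-}+c_{-+}$ are all $O(Y^{-4})$. Therefore
\begin{equation}\label{eq:c}
\omega(i,1)=-\omega(1,i)=2ic_{+-}+O(Y^{-4}).
\end{equation}

\emph{Step 3: factorization.} Let $|z|=Y$ and $|z'|=2/Y$. By \eqref{eq:Rinf},
\[
(\psi,\Omega(z,z')\psi)=-\frac i2\sum_\chi(\psi,\Sigma_0(z)\chi)(\chi,\Sigma_0(z')\psi)+O(N^{-\kappa}).
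\]
Each $\chi$ outside the range of $\Pi$ is separated from $\psi$ at some dyadic $y$, by Corollary \ref{cor:sep}(1). The $\chi$ separated at some $y\ge1$ satisfy
\[
\sum_\chi|(\chi,\Sigma_0(z')\psi)|^2\le C\sum_{y\ge1}\|[\Sigma_0(z'),t(iy)]\|^2=O(N^{-\kappa}).
\]
Those separated at some $y\le1$ satisfy the same bound for $(\psi,\Sigma_0(z)\chi)$. By the Cauchy--Schwarz inequality, all these $\chi$ may be dropped.

The remaining $\chi$ have the same momentum as $\psi$, so we may replace $\Sigma_0$ by $\Sigma$. For these $\chi$ define
\[
G_\chi=\frac{(\chi,\Sigma\psi)}{\sqrt{\Lambda_\chi\Lambda_\psi}},\qquad G'_\chi=\frac{(\psi,\Sigma\chi)}{\sqrt{\Lambda_\chi\Lambda_\psi}},
\]
where the square root equals $\Lambda_\psi(1)$ at $z=1$. By Lemma \ref{lem:eigen}(3), replacing $\Lambda_\psi$ by $\sqrt{\Lambda_\chi\Lambda_\psi}$ changes a term by a relative amount $O(|D_\chi(z)|+|D_\chi(z')|)$. The total change is $O(N^{-\kappa})$, by Lemma \ref{lem:wave} applied to $[\Sigma(z'),t(z)]$ and $[\Sigma(z),t(z')]$. Thus
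\begin{equation}\label{eq:fact}
\omega(z,z')=-\frac i2\sum_\chi G'_\chi(z)G_\chi(z')+O(N^{-\kappa}).
\end{equation}

\emph{Step 4: the two factors.} Differentiating the inversion relation in $\phi$ gives, for $\xi>0$,
\[
\Sigma(\xi)t(-\xi)+t(\xi)\Sigma(-\xi)=O(\epsilon_N(\xi)).
\]
Also $\Lambda(\xi)\Lambda(-\xi)=1+O(\epsilon_N(\xi))$ for $\psi$ and for each $\chi$. So the vectors $G=(G_\chi)$ and $G'=(G'_\chi)$ are almost odd.

By \eqref{eq:charges}, $G(1)=\frac{2S}N\psi$ and $\partial_zG(1)=\frac2N\Pi I_0\psi$. Lemma \ref{lem:odd} then gives
\[
\ell_\pm G=N^{-1}\Pi(S\pm I_0)\psi+O(Y^{-3}),
\]
and likewise for $G'$. Inserting this into \eqref{eq:fact} yields
\[
c_{+-}=-\frac i{2N^2}\big(S^2-\|\Pi I_0\psi\|^2\big)+O(Y^{-2}N^{-\kappa}).
\]
The theorem follows from \eqref{eq:HF} and \eqref{eq:c}.
\end{proof}

\begin{cor}\label{cor:compact}
\begin{enumerate}
\item For each $E_*$, the number of eigenvalues of $H_0$ below $E_*$, counted over all $S$, is bounded uniformly in $N,\gamma,\phi$.
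\item Fix $S$. Every sequence of sizes has a subsequence along which, for each $n$, the $n$-th eigenvalue converges uniformly to a continuous function $E^{(n)}(\gamma,\phi)$. The functions $\log(E^{(n)}+C)$ are Lipschitz in $\gamma$, with a constant independent of $n$.
\item At $\gamma=\frac\pi2$, the $E^{(n)}$ are the eigenvalues of $T_0+\bar T_0$ on the part of $\mathcal F^\phi$ with the given $S$.
\end{enumerate}
\end{cor}

\begin{proof}
At $\gamma=\frac\pi2$ we have $v=2$ and $e_\infty=2/\pi$. The chain consists of $N/2+S$ free fermions with one-particle energy $-2\cos(\cdot)$. Expanding at the two Fermi points, and using Jacobi's triple product, gives (3). It also gives (1) at this value of $\gamma$.

Since $\|\partial_\phi^2H_0\|\le C$, Lemma \ref{lem:eigen}(1) gives
\[
-C\le H_0(\phi+\pi s)\le H_0(\phi)+sI_0+Cs^2\qquad\text{for all real }s.
\]
Compress this to the range of $\Pi$ and optimize in $s$. We get $\|\Pi I_0\Pi\|^2\le C(E_\psi+C)$, where $C$ does not depend on $E_*$. This gives equicontinuity of the low eigenvalues in $\phi$.

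Theorem \ref{thm:flow} now gives
\[
-\frac{S^2}{2\pi}-o(1)\le\partial_\gamma\widehat E\le C(\widehat E+C)+o(1).
\]
Between $\frac\pi2-N^{-3}$ and $\frac\pi2$, the operator $H_0$ changes by $O(1/N)$. By Gronwall's lemma, a branch with energy at most $E_*$ at some $\gamma$ has bounded energy at $\frac\pi2$. Only the upper bound was used here, so this is uniform in $S$, and (1) follows. For fixed $S$, the two-sided bound and the Arzel\`a--Ascoli theorem give (2).
\end{proof}

\section{Scaling limit of the XXZ chain}\label{sec:xxz}

We prove Theorem \ref{thm:xxz}. Fix $S$ and a subsequence as in Corollary \ref{cor:compact}. We pass to further subsequences without comment.

\subsection{The currents}

Fix $\gamma$ and $\phi$. Order the eigenvectors by energy. We may assume that their values of $A$ and $\bar A$ converge, and that the matrix elements of all $J_m$ and $H_m$ converge. The limit is an inner product space $\mathcal K$, graded by $(A,\bar A)$, with finitely many levels below each energy. By Lemma \ref{lem:chiral}, for $m\ne0$ the limit operators preserve $\mathcal K$ and split as
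\[
J_m=a_m+\bar a_{-m},\qquad H_m=T_m+\bar T_{-m}.
\]
Here $a_m,T_m$ lower $A$ by $m$ and fix $\bar A$, while $\bar a_m,\bar T_m$ lower $\bar A$ by $m$ and fix $A$. For now these symbols denote the limits; we shall identify them with the Fock operators.

By the same lemma, no weight escapes to high energy. So the product of two of these operators converges to the product of their limits. On the lattice we have \eqref{eq:HH} and $[H_m,J_n]=-\frac N\pi\sin\frac{\pi n}N\,I_{m+n}$. Hence on $\mathcal K$,
\begin{equation}\label{eq:rel}
[J_m,J_n]=0,\qquad [H_m,J_n]=-nI_{m+n},\qquad [H_m,H_n]=(m-n)P_{m+n}.
\end{equation}
Taking $m=0$ shows that $I_n=a_n-\bar a_{-n}$ and $P_n=T_n-\bar T_{-n}$ for $n\ne0$. Lemma \ref{lem:eigen}(2) gives $P_0=A-\bar A$.

\begin{lem}\label{lem:alg}
Barred operators commute with unbarred ones. For $m,n,m+n\ne0$,
\[
[a_m,a_n]=0,\qquad [T_m,a_n]=-na_{m+n},\qquad [T_m,T_n]=(m-n)T_{m+n},
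\]
and the same relations hold with bars. There is an operator $K$ with $[a_m,a_{-m}]=[\bar a_m,\bar a_{-m}]=mK$ for all $m\ne0$. The self-adjoint operators $K$ and $I_0$ commute with each other, with $A$ and $\bar A$, and with all $a_n,\bar a_n$.
\end{lem}

\begin{proof}
Separate \eqref{eq:rel} by the change in $(A,\bar A)$. This gives the displayed relations. It also shows that each of $a_m,T_m$ commutes with each of $\bar a_{-n},\bar T_{-n}$ when $m\ne n$. Now $T_m$ and $a_m$ are multiples of $[T_{2m},T_{-m}]$ and $[T_{2m},a_{-m}]$. So the same holds when $m=n$.

The relation $[J_m,J_{-m}]=0$ gives $[a_m,a_{-m}]=[\bar a_m,\bar a_{-m}]$. Call this operator $mK_m$. One expression commutes with all barred operators and the other with all unbarred ones, so $K_m$ is central. For $m+n\ne0$, the identity $[T_{-m-n},[a_m,a_n]]=0$ gives $K_m=K_n$.

Finally, for every $m\ne0$,
\begin{equation}\label{eq:I0}
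mI_0=[T_m,a_{-m}]+[\bar T_{-m},\bar a_m].
\end{equation}
So $I_0$ preserves the grading. Given $n\neq0$, choose $m\ne-n$. The Jacobi identity gives $m[I_0,a_n]=-n[a_{m+n},a_{-m}]=0$. The argument for $\bar a_n$ is the same.
\end{proof}

Call a vector \emph{primary} if it is a joint eigenvector of $A,\bar A,I_0,K$ that is annihilated by $a_m$ and $\bar a_m$ for all $m>0$.

\begin{lem}\label{lem:twist}
Suppose that at twist $\phi$ there is a primary vector on which $(H_0,P_0,I_0,K)$ have the values $(E,P,\iota,K)$. Then for every real $s$, at twist $\phi+\pi s$ there is a primary vector with the values
\[
(E+s\iota+s^2K,\ \ P+sS,\ \ \iota+2sK,\ \ K).
\]
Locally in $\phi$, the low energy spaces can be identified so that the $a_n,\bar a_n$ are constant and the $H_m$ are continuous.
\end{lem}

\begin{proof}
Choose $\mathcal E$ outside the limit spectrum at a given twist. It stays outside on an interval of twists. Let $Q$ be the lattice spectral projection below $\mathcal E$. By Lemma \ref{lem:chiral}(2) and Corollary \ref{cor:compact}(1), $\|\partial_\phi Q\|\to0$ uniformly on this interval.

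Identify the ranges of $Q$ by Kato's parallel transport \cite[II.4]{Kato}. We do this for finitely many nested windows, so large that all products below stay inside them. The operators $QX$ and $XQ$ are bounded for $X=J_m,H_m$. So the transport contributes only $o(1)$ to the derivatives of their compressions. In the limit we obtain
\[
\partial_\phi J_m=0,\qquad \pi\partial_\phi H_m=I_m .
\]

Now differentiate \eqref{eq:rel}. For $n\ne0$ we get $\pi\partial_\phi I_n=-\frac1n[I_0,J_n]=0$. Hence $a_n$, $\bar a_n$ and $K$ are constant. From $I_0=[H_1,J_{-1}]$ we get $\pi\partial_\phi I_0=[I_1,J_{-1}]=2K$. Also $\pi\partial_\phi P_0=S$, by \eqref{eq:charges}. This proves the claim locally. A bounded range of $s$ is covered by finitely many such intervals.
\end{proof}

\subsection{The spectrum}

\begin{lem}\label{lem:spec}
For all $\gamma$ and $\phi$, we have $K=\frac1{2g}$. The space $\mathcal K$ is the orthogonal sum, over $u\in\Z+\phi/\pi$, of Fock modules for the nonzero modes $a_n,\bar a_n$. Each is generated by one primary vector, with
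\begin{equation}\label{eq:primary}
H_0=\tfrac g2S^2+\tfrac{u^2}{2g}-\tfrac1{12},\qquad P_0=Su,\qquad I_0=u/g .
\end{equation}
\end{lem}

\begin{proof}
Call $\gamma$ \emph{good} if, for all $\phi$, the $E^{(n)}(\gamma,\phi)$ are exactly the energies described in the lemma. The good values form a closed set, which contains $\frac\pi2$ by Corollary \ref{cor:compact}(3). We show that it is open.

Let $\gamma_*$ be good. For $\gamma$ in an interval $\mathcal U$ around $\gamma_*$, and $|\phi|\le1$, the lowest level $E^{(1)}$ is simple and uniformly isolated. Its eigenvector is therefore primary. Complex conjugation shows that $E^{(1)}$ is even in $\phi$. By Lemma \ref{lem:twist},
\[
E^{(1)}(\gamma,\phi)=E(\gamma)+K(\gamma)\phi^2/\pi^2 .
\]

Apply Theorem \ref{thm:flow} to this level, with $\delta$ smaller than the gap, so that $\Pi$ has rank one. On the lattice, the lowest eigenvalue minus $C\phi^2$ is concave in $\phi$. Hence its derivative converges, and $\|\Pi I_0\psi\|^2\to(2K\phi/\pi)^2$ boundedly. Integrate in $\gamma$ and compare powers of $\phi$. This gives
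\[
E'=-\frac{S^2}{2\pi},\qquad K'=\frac2\pi K^2 .
\]
Since $g'=-1/\pi$ and $\gamma_*$ is good, the solution on $\mathcal U$ is $E=\frac g2S^2-\frac1{12}$ and $K=\frac1{2g}$.

At $\phi=0$ the ground state is translation invariant, by the Perron--Frobenius theorem. So it has $P_0=0$. Lemma \ref{lem:twist} now gives a primary vector with the values \eqref{eq:primary} at every twist $\pi u$. The twist $\pi u$ is unitarily equivalent to $\phi$ when $u\in\Z+\phi/\pi$. So $\mathcal K$ contains all these primary vectors. They generate Fock modules, since $K>0$. The modules are orthogonal, since $I_0$ takes different values on them.

Thus on $\mathcal U$ the limit spectrum contains the stated one, with multiplicities. Fix $\phi$. Let $b(\gamma)\in(-\infty,\infty]$ be the lowest level left after the stated levels are removed. Both spectra are locally finite and move continuously, so $b$ is continuous. Where it is finite, $b$ equals one of the $E^{(n)}$. There $\log(b+C)$ is Lipschitz with a fixed constant, by Corollary \ref{cor:compact}(2). But $b(\gamma_*)=\infty$. Hence $b=\infty$ on all of $\mathcal U$.

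So every $\gamma$ is good, and the Fock modules just constructed exhaust $\mathcal K$.
\end{proof}

\subsection{The Virasoro generators}

Exclude first a countable set of twists, so that $u\neq0$, and so that for different $u$ neither the values of $A$ nor those of $\bar A$ differ by an integer. Then $T_m$ and $\bar T_m$ preserve each Fock module.

Fix one module. By \eqref{eq:I0} and Lemma \ref{lem:alg}, $[T_m,a_{-m}]$ commutes with all $a_n$ and $\bar a_n$. So it is a scalar $m\lambda_m$. The operator
\[
T_m-g\sum_{n\ne0,m}{:}a_na_{m-n}{:}-2g\lambda_ma_m
\]
commutes with all $a_n,\bar a_n$ and has nonzero degree. Therefore it vanishes.

Reflection of the chain, composed with complex conjugation, is antiunitary and commutes with every $H_m$ and $J_m$. The primary vector is the only one with its values of $(A,\bar A)$. Hence $\lambda_m$ is real, and taking adjoints gives $\lambda_{-m}=\lambda_m$.

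The relation for $[T_m,T_n]$ gives $m\lambda_m-n\lambda_n=(m-n)\lambda_{m+n}$. The case $(m,n)=(2,-1)$ gives $\lambda_2=\lambda_1$. The cases $n=1$ then show that all $\lambda_m$ have one value $\lambda$. Define $\bar\lambda$ in the same way for the barred operators.

Equation \eqref{eq:I0} gives $\lambda-\bar\lambda=u/g$. The relation $[H_1,H_{-1}]=2P_0$ gives $g(\lambda^2-\bar\lambda^2)=Su$. Therefore
\[
\lambda=\tfrac12(S+u/g),\qquad \bar\lambda=\tfrac12(S-u/g).
\]
So $T_m$ and $\bar T_m$ are the Sugawara operators of \eqref{eq:boson}. By \eqref{eq:primary}, $A=T_0$ and $\bar A=\bar T_0$. The excluded twists follow by the continuity in Lemma \ref{lem:twist}.

Only finitely many $S$ contribute below each energy. We have shown that every subsequence has a further subsequence with the same limit, up to a unitary that preserves energy. A diagonal argument over energy windows and modes therefore gives identifications along the full sequence. Fix an energy-ordered basis of $\mathcal F^\phi$, and extend the identifications to isometries onto the span of its first $2^N$ vectors. The convergence is strong by Lemma \ref{lem:chiral}(1). This proves Theorem \ref{thm:xxz}. \qed

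\section{Scaling limit of anyonic chains}\label{sec:anyon}

\subsection{A trace identity}

Let $\gamma=\pi/p$. The TL generators act on the XXZ chain by
\[
e_j=e_\infty-h_j+\tfrac i2\sin\gamma\,(\sigma_j^z-\sigma_{j+1}^z).
\]
In this representation,
\[
\widetilde H_m=H_m+\tfrac{N\eta}\pi\sin\tfrac{\pi m}N\,J_m .
\]
These operators do not satisfy $\widetilde H_m^\dagger=\widetilde H_{-m}$, but $\widetilde H_0=H_0$ is self-adjoint.

Write $\tr_\phi$ for the trace on the XXZ chain with twist $\phi$. Write $\tr_{\mathrm{an}}$ for the trace on all closed anyonic paths, with both parities of $l_1$.

\begin{lem}[\cite{Pas,DSZ}]\label{lem:trace}
For every polynomial $w$ in $e_1,\dots,e_N$,
\[
\tr_{\mathrm{an}}w=\sum_{s=0}^{p-1}\tr_{s\gamma}\big(\mathbf 1_{\{S\in p\Z\}}\,w\big)-\tr_0w .
\]
\end{lem}

\begin{proof}
Close the diagram of a monomial $w$ on a torus. It has $n$ contractible loops, and an even number $l$ of parallel loops in a primitive homology class $(\alpha,\beta)$. Summing over heights, and over loop orientations respectively, gives the standard expansions
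\[
\tr_{\mathrm{an}}w=(2\cos\gamma)^n\sum_{s=1}^{p-1}(2\cos s\gamma)^l,\qquad
\tr_\phi(e^{2i\theta S}w)=(2\cos\gamma)^n\big(2\cos(\alpha\phi+\beta\theta)\big)^l .
\]
Let $\phi$ and $\theta$ run over $\gamma\Z$ modulo $\pi$. Then $\alpha\phi+\beta\theta$ takes each such value $p$ times. Sum the second formula, divide by $p$, and subtract the term $s=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

On each $\mathcal F^\phi$, define the Feigin--Fuchs operators
\[
L_m=T_m+\eta m\,a_m+\tfrac c{24}\delta_{m,0},\qquad \bar L_m=\bar T_m-\eta m\,\bar a_m+\tfrac c{24}\delta_{m,0}.
\]
They form two commuting Virasoro algebras with central charge $1-6\eta^2/g=c$. By Theorem \ref{thm:xxz}, on the XXZ chain $\widetilde H_m$ converges strongly to $L_m+\bar L_{-m}-\frac c{12}\delta_{m,0}$. Its adjoint also converges strongly.

For fixed $N$, a function of $\widetilde H_0$ is given by one polynomial in all the representations involved. So Lemma \ref{lem:trace} applies to words in the $\widetilde H_m$ and in spectral projections of $\widetilde H_0$. The unit shift exchanges the two parities of $l_1$, and multiplies $\widetilde H_m$ by $e^{-2\pi im/N}$. Hence the trace on $\mathcal W_N$ is asymptotically half of $\tr_{\mathrm{an}}$.

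Let $Q$ be the spectral projection of $\widetilde H_0$ below a generic $\mathcal E$. Let $Q'$ be the one below a generic $\mathcal E'>\mathcal E+|m|$. On $\mathcal W_N$ we have $\widetilde H_m^\dagger=\widetilde H_{-m}$. The trace identity therefore gives three conclusions:
\begin{itemize}
\item the low energy spectrum converges, with multiplicities;
\item $\tr(Q\widetilde H_{-m}Q'\widetilde H_mQ)$ is bounded;
\item $\|(1-Q')\widetilde H_mQ\|^2\le\tr(Q\widetilde H_{-m}(1-Q')\widetilde H_mQ)\to0$.
\end{itemize}
Along a subsequence, the $\widetilde H_m$ thus converge strongly to operators on an inner product space $\mathcal V'$. Traces of words over an energy window of $\mathcal V'$ are the corresponding signed sums of traces on the spaces $\mathcal F^\phi$.

On $\mathcal V'$, define for $m\neq0$
\[
L_m=\tfrac12\big(\widetilde H_m-\tfrac1m[\widetilde H_0,\widetilde H_m]\big),\qquad
\bar L_{-m}=\tfrac12\big(\widetilde H_m+\tfrac1m[\widetilde H_0,\widetilde H_m]\big).
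\]
Put $L_0=\frac12[L_1,L_{-1}]$ and $\bar L_0=\frac12[\bar L_1,\bar L_{-1}]$. The same formulas hold on each $\mathcal F^\phi$.

Let $X$ be a polynomial in the $\widetilde H_m$ that vanishes on every $\mathcal F^\phi$. On $\mathcal V'$, its adjoint is again such a polynomial expression, so $\tr(QX^\dagger XQ)=0$ for all $Q$. Thus $X=0$ on $\mathcal V'$. Consequently $\mathcal V'$ is a unitary representation of two commuting Virasoro algebras with central charge $c$, and $\widetilde H_0=L_0+\bar L_0-\frac c{12}$.

The trace identity also computes the character $\tr q^{L_0-c/24}\bar q^{\bar L_0-c/24}$ of $\mathcal V'$. It is
\[
\frac12\Bigg(\sum_{u\in\frac1p\Z,\ S\in p\Z}-\sum_{u,S\in\Z}\Bigg)
\frac{q^{(gS+u)^2/4g}\ \bar q^{(gS-u)^2/4g}}{(q\bar q)^{1/24}\prod_{n\ge1}(1-q^n)(1-\bar q^n)} .
\]
By the Coulomb gas identity of \cite{DSZ}, this is the character of $\mathcal V$. A unitary representation with energy bounded below and finite-dimensional levels is a direct sum of irreducible lowest weight modules. It is therefore determined by its character, and $\mathcal V'\cong\mathcal V$.

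The limit does not depend on the subsequence. We construct the isometries $\rho_N$ as at the end of section \ref{sec:xxz}, and obtain (1) and (2). Part (3) follows from \eqref{eq:HH}, applied to $[\widetilde H_0,\widetilde H_m]$ for $m\ne0$ and to $[\widetilde H_1,\widetilde H_{-1}]$ for $m=0$. \qed

\begin{proof}[Proof of Corollary \ref{cor:unitary}]
The limit generator is essentially self-adjoint on $\mathcal V$ \cite{GW}. Strong convergence of self-adjoint operators on a core implies strong convergence of their exponentials \cite[Theorems VIII.21 and VIII.25]{RS}. Products converge because the factors are uniformly bounded.
\end{proof}

\begin{rmk}
The same proof applies to Pasquier's chain on any $ADE$ diagram with Coxeter number $p\ge4$. Write the characteristic polynomial of the Coxeter element as $\prod_{n\mid p}(x^n-1)^{\varepsilon_n}$. In the loop expansion, $s$ now runs over the exponents of the diagram. The right side of Lemma \ref{lem:trace} becomes
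\[
\sum_{n\mid p}\varepsilon_n\sum_{s=0}^{n-1}\tr_{s\pi/n}\big(\mathbf 1_{\{S\in n\Z\}}\,w\big).
\]
The resulting character is the modular invariant attached to the diagram \cite{Pas,DSZ}. The diagram $D_4$ gives the three-state Potts chain.
\end{rmk}

\section{Conjectures and future directions}

Theorem \ref{thm:main} is the periodic form of the statement conjectured in \cite{ZW}. It does not prove Conjectures 4.3 and 5.5 of that paper as written, for three reasons.

First, those conjectures concern open chains, whose limits should be single chiral modules. The XXZ chain that enters the open trace identity is not self-adjoint. Our a priori bounds do not apply to it.

Second, they ask for polynomial rates of convergence. The estimates in sections \ref{sec:wave} and \ref{sec:flow} are polynomial, but the compactness argument in section \ref{sec:xxz} gives no rate.

Third, they ask for lattice operators that shift the energy by at most $|m|$ at finite size, and that approximate $L_m$ in norm on low energy vectors. We prove convergence in norm for $\widetilde H_m$, but only convergence of matrix elements for $\widetilde P_m$. The anomalous central terms found in \cite{GJS} suggest that $\widetilde P_m$ does not converge strongly when $k\ge3$. We have not proved this.

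\appendix
\section*{Appendix: Proof of Lemma \ref{lem:inv}}

\emph{Part (1).} For real $x$, every $L_{\alpha j}$ is unitary. For $\im x=\pi$, crossing turns the entries of a product of consecutive $L_{\alpha j}$ into entries of a product of unitaries. The entries are bounded in the strip, so the Phragm\'en--Lindel\"of principle gives the bound. Taking the adjoint of $t$, transposing in $\alpha$, and using crossing gives $t(z)^\dagger=t(-\bar z)$.

\emph{Part (2).} We have $R(i\pi)=2\Pi_0$. The Yang--Baxter equation therefore gives
\[
\Pi_0R_{\alpha'j}(x+i\pi)R_{\alpha j}(x)(1-\Pi_0)=0 .
\]
The diagonal block on the range of $\Pi_0$ is the scalar
\[
\frac{\wa(x)\wa(-x)+\wb(x)\wb(-x)+\sin^2\gamma}{2\,\wa(x)\wa(-x)}=1 .
\]

\emph{Part (3).} Let $\gamma<\frac\pi2$. On the range of $1-\Pi_0$, use the basis
\[
+={\uparrow\uparrow},\qquad 0=\frac{{\uparrow\downarrow}-{\downarrow\uparrow}}{\sqrt{2\cos\gamma}},\qquad -={\downarrow\downarrow},
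\]
and treat it as orthonormal. Direct multiplication shows that the other diagonal block is
\[
\frac{\wb(x)}{\wa(x)\wa(-x)}\,B(x).
\]
Here $B(x)$ acts as $-\wa(x)$ on $(+,\uparrow)$ and on $(-,\downarrow)$. On the pair $(+,\downarrow),(0,\uparrow)$, and on the pair $(-,\uparrow),(0,\downarrow)$, it acts as
\[
\begin{pmatrix}\wa(-x)&\pm d\\ \mp d&-\wb(x)\end{pmatrix},\qquad d=\sin\gamma\,\sqrt{2\cos\gamma}.
\]
Note that $d^2=\sin^2\frac{3\gamma}2-\sin^2\frac\gamma2$.

On $\im x=-\frac\pi2$ we have $-\wb(x)=\overline{\wa(-x)}$ and $|\wa(-x)|^2+d^2=|\wa(x)|^2$. So the block is unitary there.

On $\im x=\frac\pi2$, transpose in the auxiliary space and exchange $+$ with $-$. This exchanges the entries $\wa(-x)$ and $-\wa(x)$. Now $\wb(x)=\overline{\wa(x)}$ and $|\wa(x)|^2+d^2=|\wa(-x)|^2$. So the transformed block is unitary.

The twist acts trivially on the range of $\Pi_0$, and by a diagonal unitary on the three vectors above. Hence each entry of the product of the $N$ blocks has norm at most $1$ on both lines $\im x=\pm\frac\pi2$. It is bounded between them, and it vanishes to order $N$ at $x=0$. The function $\tanh(x/2)=(z-1)/(z+1)$ has modulus $1$ on both lines. Dividing by its $N$-th power and applying the Phragm\'en--Lindel\"of principle bounds each entry by $\epsilon_N(z)$.

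By part (2), the product of the blocks is $U_{\alpha'}(-z)U_\alpha(z)(1-\Pi_0)$, and its trace is $\mathsf r(z)$. Returning to the original basis costs a factor $C(\cos\gamma)^{-1/2}$ in the entries, and nothing in the trace. The derivative $\partial_\phi\mathsf r$ is an average of $N$ such traces, each with a bounded diagonal matrix inserted. The same argument bounds it by $C\epsilon_N(z)$. The bounds on $\mathsf r$ and $\partial_\phi\mathsf r$ extend to $\gamma=\frac\pi2$ by continuity. \qed

\end{document}
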